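\documentclass[a4paper]{amsart}

\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\hn}{h_{\mathsf{NAF}}}
\DeclareMathOperator{\val}{val}

\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{example}{Example}
\newtheorem*{remark}{Remark}
\newtheorem*{defi}{Definition}

\title{On the Growth Series of Sol Groups and Other Digital Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{growth series, conjugacy growth, Sol geometry, Baumslag--Solitar group, quasiadditive function, finite automaton}

\begin{document}
\maketitle

\begin{abstract}
In this paper, we prove that the fundamental groups of closed Sol manifolds have rational growth series with respect to every finite generating set. The same holds for hyperbolic torus bundles of any dimension, for the soluble Baumslag--Solitar groups and for lamplighter groups with finite abelian lamps. The proof treats the word length as a function of a digit expansion and shows that it is additive up to a bounded error. As a second application, we show that the conjugacy growth series of the torus bundle groups, Baumslag--Solitar groups and lamplighter groups just mentioned are transcendental for every finite generating set.
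\end{abstract}

\section{Introduction}

The rationality of growth series of groups has been studied for more than forty years (see, e.g., \cite{Benson,Cannon,NS,Stoll,DS}). Let $S=S^{-1}$ be a finite generating set of a group $G$. We write $|g|$ for the word length of $g$, and $\ell(g)$ for the least word length of a conjugate of $g$. The \emph{growth series} and the \emph{conjugacy growth series} are
\[
\sum_{g\in G} z^{|g|}\qquad\text{and}\qquad \sum_{[g]} z^{\ell(g)},
\]
where the second sum runs over the conjugacy classes. The growth series is rational for every $S$ if $G$ is hyperbolic \cite{Cannon,NS}, virtually abelian \cite{Benson}, or the integer Heisenberg group \cite{DS}. In general, however, rationality depends on $S$, as Stoll \cite{Stoll} discovered.

For soluble groups of exponential growth, the known results concern particular generating sets. They cover the Baumslag--Solitar groups $BS(1,q)$ \cite{Brazil,CEG}, wreath products \cite{Johnson}, and certain torus bundle groups of even trace \cite{Parry} and of odd trace \cite{CHP}. Putman \cite{Putman} proved that every three-dimensional Sol group has a subgroup of finite index with rational growth for a suitable generating set. This leaves open what happens for the Sol group itself, for other generating sets, and in higher dimensions. We settle all three questions, for the following class of groups.

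\begin{defi}
A finitely generated group $G$ is called \emph{digital} if it has a subgroup of finite index $H=K\rtimes\langle t\rangle$, with $K$ abelian and $t$ of infinite order, such that the automorphism $\tau\colon k\mapsto tkt^{-1}$ of $K$ satisfies
\[
P(\tau)=0
\]
for some polynomial $P\in\Z[x]$ that has no zero of modulus $1$. Nonzero constants are allowed for $P$.
\end{defi}

Our main result, Theorem~\ref{thm:rational}, states that \emph{every digital group has a rational growth series with respect to every finite generating set}. To our knowledge, no soluble group of exponential growth was known to have this property. Theorem~\ref{thm:conj} adds that the conjugacy growth series is transcendental for every $S$ if $G=H$ and $K$ is infinite. Ciobanu, Evetts and Ho \cite{CEH} proved this for $BS(1,q)$ with its standard generators and conjectured it for all generating sets. The lamplighter group with its standard generators was treated by Mercier \cite{Mercier}.

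The guiding idea comes from Kropf and Wagner \cite{KW}, who call a function $f$ on the nonnegative integers \emph{$q$-quasiadditive} if, for some fixed $r$,
\[
f(q^{k+r}a+b)=f(a)+f(b)\qquad(0\le b<q^k).
\]
In their examples, a block of zeros resets the carry. An expansion thus falls into independent pieces, from which the generating function is assembled. One of these examples is essentially a word length, as we will see. For an arbitrary generating set, we do not wait for a reset to occur: we show that one can be forced at any position for a bounded cost. It is this principle that we take from \cite{KW}, rather than any of its theorems.

Several other ingredients have a history as well. Words in metabelian groups are described by flows in \cite{DLS,MRUV}. Finite sets of carries are the basis of Frougny's automata \cite{Frougny}, and rounding with the help of $1/P$ is familiar from symbolic dynamics \cite{ES}. Automata that compare two representatives by a bounded counter are used in \cite{NS,FS} and, closest to our setting, by Putman \cite{Putman}. The new steps, which remove all assumptions on $S$, are those of Section~\ref{sec:quasi}.

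We begin with examples in the next section, and collect basic facts on digits and flows in Section~\ref{sec:elementary}. Section~\ref{sec:quasi} establishes the approximate additivity of the word length. The last two sections contain the two theorems.

\section{Examples of digital groups}\label{sec:examples}

The definition covers several families that are usually treated separately.

\subsection*{Baumslag--Solitar groups and the nonadjacent form}

For $|q|\ge2$, the group
\[
BS(1,q)=\langle a,t\mid tat^{-1}=a^q\rangle
\]
is digital, with $K=\Z[1/q]$ and $P=x-q$. Take $q=2$ and $S=\{a^{\pm1},t^{\pm1}\}$. Let $\hn(n)$ be the number of nonzero digits in the nonadjacent form of $n$, which is the least number of terms in a representation $n=\sum\pm2^i$ \cite{Reitwiesner}. Then
\[
|a^nt^m|=m+\hn(n)\qquad(0\le n<2^m).
\]
Indeed, the nonadjacent form $\epsilon_m\cdots\epsilon_0$ gives the word $a^{\epsilon_0}t\cdots ta^{\epsilon_m}$. Conversely, any word for $a^nt^m$ contains at least $m$ letters $t$, and its letters $a^{\pm1}$ express $n$ as a signed sum of powers of $2$. Negative exponents do not help, since $\hn(2n)=\hn(n)$.

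The identity $\hn(2^{k+2}c+b)=\hn(c)+\hn(b)$ from \cite{KW} therefore says that
\begin{equation}\label{eq:naf}
|g\,t^2g'|=|g|+2+|g'|
\end{equation}
for elements $g,g'$ of this form. Proposition~\ref{prop:additive} will provide a substitute for \eqref{eq:naf} in all digital groups.

\subsection*{Torus bundles and Sol manifolds}

If $A\in GL_d(\Z)$ has no eigenvalue of modulus $1$, then the \emph{hyperbolic torus bundle group} $\Z^d\rtimes_A\Z$ is digital, with $P$ the characteristic polynomial of $A$. Every closed $3$-manifold with Sol geometry is finitely covered by such a bundle with $d=2$ \cite{Scott}, so its fundamental group is digital. More generally, Eskin, Fisher and Whyte \cite{EFW} proved that every finitely generated group quasi-isometric to Sol is virtually a lattice in Sol. All these groups are thus digital.

\subsection*{Lamplighter groups and rational bases}

If $L$ is a finite abelian group, then $L\wr\Z$ is digital, with the constant polynomial $P=|L|$. Another example is $\Z[1/6]\rtimes\Z$, where $t$ acts as multiplication by $3/2$ and $P=2x-3$.

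\section{Elementary properties}\label{sec:elementary}

From now on, we fix a digital group $G$ and a generating set $S$. Implied constants may depend on these data and on finite sets that have been fixed, but never on the group element or on the position in its expansion.

We write $K$ additively, as a module over $\Lambda=\Z[x,x^{-1}]$ with $x$ acting as $\tau$. Since $H$ is finitely generated, this module has finitely many generators $k_1,\ldots,k_r$. Let $\|P\|_1$ be the sum of the absolute values of the coefficients of $P$. Our set of \emph{digits} is
\[
D=\{a_1k_1+\cdots+a_rk_r : a_i\in\Z,\ |a_i|\le\|P\|_1\},
\]
and we put $K_m=\{\sum_{0\le i<m}\tau^id_i : d_i\in D\}$. The assumption on $P$ means that $1/P$ has a Laurent expansion on the unit circle whose coefficients decay exponentially in both directions.

\begin{lemma}\label{lem:digits}
Let $E$ be a finite subset of $K$.
\begin{itemize}
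\item Every sum of $L\ge1$ elements of $\bigcup_{|i|\le j}\tau^iE$ has the form $\sum_{|i|\le J}\tau^id_i$ with $d_i\in D$ and $J=j+O(\log 2L)$.
\item For $m\ge1$, every coset of $(1-\tau^m)K$ contains an element of $K_m$.
\end{itemize}
\end{lemma}

\begin{proof}
For $f\in\Lambda$, let $f^*\in\Lambda$ be obtained by rounding each coefficient of $f/P$ to a nearest integer. Then
\begin{equation}\label{eq:round}
f-Pf^*=P\cdot(f/P-f^*)
\end{equation}
acts on $K$ in the same way as $f$, and its coefficients are at most $\|P\|_1$ in absolute value.

The given sum equals $\sum_l f_l(\tau)k_l$, where $\|f_l\|_1=O(L)$ and all exponents of $f_l$ have absolute value at most $j+O(1)$. By exponential decay, the exponents of $f_l^*$ have absolute value at most $j+O(\log 2L)$. This gives the first statement. For the second, round in $\mathbb{R}[x]/(x^m-1)$ instead, where $P$ is invertible.
\end{proof}

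In particular, every element of $K$ has a finite expansion with digits in $D$. Next we show that only finitely many carries arise when two expansions are compared.

\begin{lemma}\label{lem:carry}
For every finite set $E\subseteq K$ containing $0$, there is a finite set $X\subseteq K$ with the following property. If $e_i\in E$ are almost all zero and $\sum_i\tau^ie_i=0$, then
\[
\sum_{i<h}\tau^ie_i\in\tau^hX\qquad\text{for all }h\in\Z.
\]
\end{lemma}

\begin{proof}
By shifting, we may assume that $h=0$. Let $\pi\colon\Lambda^r\to K$ be the surjection given by $k_1,\ldots,k_r$. As $\Lambda$ is Noetherian, $\ker\pi$ has finitely many generators $n_j$. Fix a preimage $\tilde e$ of each $e\in E$, with $\tilde0=0$.

The vector $f=\sum_ix^i\tilde e_i$ has bounded coefficients and lies in $\ker\pi$, say $f=\sum_jg_jn_j$. Replacing each $g_j$ by $g_j'=g_j-Pg_j^*$ as in \eqref{eq:round}, we obtain
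\[
f-\sum_jg_j'n_j=Pu\qquad\text{for some }u\in\Lambda^r.
\]
The left side has bounded coefficients. Since the coefficients of $1/P$ are summable, those of $u$ are bounded too.

Let $g_{j,i}'\in\Z$ and $u_i\in\Z^r$ be the coefficients of $x^i$ in $g_j'$ and $u$, and set
\[
w_i=\tilde e_i-\sum_jg_{j,i}'n_j-Pu_i .
\]
These vectors lie in a fixed finite subset of $\Lambda^r$, and they satisfy $\pi(w_i)=e_i$ and $\sum_ix^iw_i=0$. Hence
\[
\sum_{i<0}x^iw_i=-\sum_{i\ge0}x^iw_i
\]
has bounded coefficients, and its exponents are bounded from above and from below. It can only take finitely many values, and we apply $\pi$.
\end{proof}

Let us now turn words into expansions. Choose a set $R$ of representatives of the cosets $Hg$, with $1\in R$. Every element of $G$ is uniquely of the form $kv$, with $k\in K$ and
\[
v\in V=\{t^hy : h\in\Z,\ y\in R\}.
\]
We call $h$ the \emph{level} of $t^hy$. For $v\in V$ and $s\in S$, write $vs=kv'$ and draw an edge $e=(v,s)$ from $v$ to $v'$ with \emph{value} $\val(e)=k$. The level of an edge is the level of its initial vertex. Left multiplication by $t$ is an automorphism of this graph, which raises levels by $1$ and applies $\tau$ to values. In particular, there is an integer $\rho\ge1$ such that no edge changes the level by more than $\rho$.

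The value of a walk is the sum of the values of its edges. The walk that starts at $u$ and reads a word $w$ ends at $v$ with value $k$ if and only if $uw=kv$. So the shortest walk from $u$ to $v$ with value $k$ has length $|u^{-1}kv|$.

\begin{lemma}\label{lem:connect}
Let $E\subseteq K$ be finite. If the levels of $u$ and $v$ lie in $[h-j,h+j]$ and $k$ is a sum of $L\ge1$ elements of $\bigcup_{|i-h|\le j}\tau^iE$, then there is a walk from $u$ to $v$ with value $k$ and length $O(j+\log 2L)$.
\end{lemma}

\begin{proof}
We may assume that $h=0$, so that $|u|$ and $|v|$ are $O(j+1)$. Lemma~\ref{lem:digits} gives
\[
k=t^{-J}(d_{-J}t)\cdots(d_Jt)\,t^{-J-1},
\]
which has length $O(j+\log 2L)$.
\end{proof}

Since $K$ is abelian, the value of a walk does not depend on the order of its edges. A \emph{flow} $F$ is a finite multiset of edges. Its \emph{weight} $\|F\|$ is the number of its edges and $\val(F)$ is the sum of their values, both counted with multiplicity. Its \emph{boundary} $\partial F$ assigns to each vertex its indegree minus its outdegree. We write $[v]$ for the indicator function of a vertex $v$. Connectivity always refers to the underlying undirected graph.

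\begin{defi}
An \emph{expansion} of $g=kv$ is a flow $F$ with $\val(F)=k$ and $\partial F=[v]-[1]$ whose edges, together with the vertex $1$, form a connected graph. It is \emph{optimal} if its weight is minimal.
\end{defi}

By Euler's theorem, a connected flow that contains $u$ and has boundary $[v]-[u]$ can be traversed by a walk from $u$ to $v$. Therefore the optimal expansions of $g$ have weight $|g|$.

\section{Quasiadditivity of the word length}\label{sec:quasi}

In this section, we show that an optimal expansion can be cut at any level for a bounded cost. The first task is to bound the number of edges that the cut affects.

\subsection{How often can a shortest walk visit a level?}

A shortest walk may well run through the same levels several times. The following lemma limits this.

\begin{lemma}\label{lem:bounded}
There is a constant $M$ such that a walk which is shortest among those with the same endpoints and the same value has at most $M$ steps on each level.
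\end{lemma}

\begin{proof}
Fix a level $h$. For $j\ge\rho$, let $N(j)$ be the number of steps whose level lies in the window $[h-j,h+j]$. Suppose that $N(j)\ge1$, and delete these steps. There remain an initial and a final piece, possibly empty, and a number of intermediate pieces.

Since $j\ge\rho$, an intermediate piece cannot jump over the window. It is either an \emph{upper} piece, with both endpoints within $\rho$ of level $h+j$, or a \emph{lower} piece, with both endpoints within $\rho$ of level $h-j$. Its first step lies outside the window but within $j+\rho$ of level $h$. Thus there are at most $N(j+\rho)-N(j)$ intermediate pieces.

We build a new walk from the initial piece, all upper pieces, all lower pieces and the final piece, in this order. Two consecutive upper pieces, or two consecutive lower pieces, are joined by a walk of value $0$ and length $O(1)$. At least one and at most three further connections are needed, all between vertices within $j+\rho$ of level $h$. One of them is given the total value of the deleted steps, and the others value $0$. By Lemma~\ref{lem:connect}, they have length $O(j+\log 2N(j))$.

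The new walk has the same endpoints and value as the old one, so it is not shorter. Hence, for some constant $C\geq 1$,
\begin{equation}\label{eq:iso}
N(j)\le C\big(N(j+\rho)-N(j)\big)+C\big(j+\log 2N(j)\big).
\end{equation}
Choose $C'\ge1$ so large that $C(j+\log 2N)\le N/2$ whenever $j\ge1$ and $N\ge C'j$. Let $j_0\ge2C\rho$ be an integer. If $j\ge j_0$ and $N(j)\ge C'j$, then \eqref{eq:iso} yields
\[
N(j+\rho)\ge\Big(1+\frac1{2C}\Big)N(j)\ge C'(j+\rho).
\]
So $N(j_0)\ge C'j_0$ would force $N(j)\to\infty$, which is impossible for a finite walk. We can take $M=C'j_0$.
\end{proof}

We call a flow \emph{bounded} if it has at most $M$ edges on each level. Optimal expansions are bounded. For a bounded flow, the total value of the edges on level $i$ lies in $\tau^iE$ for a fixed finite set $E$, so Lemma~\ref{lem:carry} applies to differences of bounded flows.

\subsection{When can an expansion be cut?}

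We write $F_{<h}$ and $F_{\ge h}$ for the parts of $F$ on the levels indicated, and $W_h$ for the set of vertices with level in $[h-\rho,h+\rho]$. No edge jumps over $W_h$. An edge with an endpoint below $W_h$ has level less than $h$, and an edge with an endpoint above $W_h$ has level greater than $h$. For a bounded connected flow $F$, this has two consequences.
\begin{itemize}
\item[(C1)] The boundary of $F_{<h}$ agrees with $\partial F$ below $W_h$, vanishes above $W_h$, and is $O(1)$ on $W_h$. The same holds for $F_{\ge h}$ with ``below'' and ``above'' interchanged.
\item[(C2)] If $F$ has a vertex of level at least $h$, then each of its vertices of level less than $h$ is joined to $W_h$ within $F_{<h}$. If $F$ has a vertex of level less than $h$, then each of its vertices of level at least $h$ is joined to $W_h$ within $F_{\ge h}$.
\end{itemize}
For (C2), follow a path in $F$ until it first meets $W_h$; the path may be empty. The next lemma takes over the role of the block of zeros.

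\begin{lemma}\label{lem:repair}
Fix a constant $C$ and a finite set $X\subseteq K$. Let $Y$ be a flow, and let $u,v\in V$, $k\in K$ and $h\in\Z$ be such that
\begin{itemize}
\item $\partial Y-[v]+[u]$ vanishes outside $W_h$ and is at most $C$ in absolute value,
\item $k-\val(Y)\in\tau^hX$,
\item $u$ and all edges of $Y$ are joined to $W_h$ within $Y$.
\end{itemize}
Then $|u^{-1}kv|\le\|Y\|+O(1)$.
\end{lemma}

\begin{proof}
The values of $\partial Y-[v]+[u]$ add up to zero. We can therefore cancel them by adding to $Y$ a bounded number of walks of value $0$ between vertices of $W_h$. We also add a closed walk of value $k-\val(Y)$ that visits every vertex of $W_h$. By Lemma~\ref{lem:connect}, all these walks can be chosen with length $O(1)$. The resulting flow is connected, contains $u$, and has boundary $[v]-[u]$ and value $k$. It remains to apply Euler's theorem.
\end{proof}

It follows that an optimal expansion is nearly optimal below every level.

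\begin{prop}\label{prop:prefix}
There is a constant $C_0$ such that
\[
\|F_{<h}\|\le\|F'_{<h}\|+C_0
\]
for all $h$, whenever $F$ is an optimal expansion and $F'$ is a bounded expansion of the same element.
\end{prop}

\begin{proof}
There is nothing to prove if $F_{<h}$ is empty. If $F'_{\ge h}$ is empty, then $\|F'_{<h}\|=\|F'\|\ge\|F\|$.

Otherwise, let $g=kv$ be the element in question, and apply Lemma~\ref{lem:repair} to $Y=F'_{<h}+F_{\ge h}$ and $u=1$. The first condition follows from (C1). The second follows from Lemma~\ref{lem:carry}, because
\[
k-\val(Y)=\val(F_{<h})-\val(F'_{<h})\qquad\text{and}\qquad\val(F)=\val(F').
\]
For the third, note that $F'$ has a vertex of level at least $h$, that $F$ has a vertex of level less than $h$, and that $1$ is a vertex of both; so (C2) applies. We obtain
\[
\|F\|=|g|\le\|F'_{<h}\|+\|F_{\ge h}\|+O(1),
\]
as required.
\end{proof}

Let $\B$ be the monoid generated by $Dt$. Its elements, which we call \emph{blocks}, are the products
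\[
(d_0t)\cdots(d_{m-1}t)=kt^m,\qquad k=\sum_{0\le i<m}\tau^id_i\in K_m .
\]
Multiplying blocks amounts to concatenating their digit strings. We can now state the counterpart of \eqref{eq:naf}.

\begin{prop}\label{prop:additive}
There is a constant $C_1$ such that all blocks $g,g'$ satisfy
\[
|g|+|g'|-C_1\le|gg'|\le|g|+|g'|.
\]
\end{prop}

\begin{proof}
Only the first inequality needs a proof. Let $g=kt^m$ and $g'=k't^{m'}$, where we may assume $m,m'\ge1$. Let $F$ be an optimal expansion of $gg'$. Comparing $F$ with the concatenated digit string, we find from Lemma~\ref{lem:carry} that
\[
k-\val(F_{<m})=\val(F_{\ge m})-\tau^mk'\in\tau^mX
\]
for a fixed finite set $X$, which we may take to be symmetric.

The flow $F$ has vertices on the levels $0$ and $m+m'$. In view of (C1) and (C2), Lemma~\ref{lem:repair} applies twice with $h=m$. With $Y=F_{<m}$, $u=1$, $v=t^m$ and value $k$, it gives $|g|\le\|F_{<m}\|+O(1)$. With $Y=F_{\ge m}$, $u=t^m$, $v=t^{m+m'}$ and value $\tau^mk'$, it gives $|g'|\le\|F_{\ge m}\|+O(1)$. Now add the two inequalities.
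\end{proof}

\section{A rationality theorem for digital groups}\label{sec:rational}

In this section, we select one optimal expansion for each group element and show that a finite automaton recognises the selection.

To each level $h$ of a bounded expansion of $g=kv$, we assign a letter. It records the multiplicities of the edges $(t^hy,s)$ for $y\in R$ and $s\in S$. It also carries a mark if $h=0$, and a second mark naming $y$ if $v=t^hy$. The alphabet is finite, and almost all levels get the \emph{blank} letter, which has no edges and no marks. Reading the levels upwards from the first to the last nonblank letter, we obtain the \emph{code} of the expansion. The code determines both the expansion and $g$.

Fix a total order on the alphabet. Write $F'\prec F$ if $F'$ has the smaller letter on the lowest level where the two differ. Each $g$ has finitely many optimal expansions, and we call the least of them \emph{canonical}.

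\begin{defi}
Let $F$ and $F'$ be bounded expansions of the same element, and put $\Delta(h)=\|F_{<h}\|-\|F'_{<h}\|$. We say that $F'$ \emph{beats} $F$ if one of the following occurs as $h$ increases:
\begin{itemize}
\item $\Delta$ leaves the interval $[-C_0,C_0]$, and does so for the first time by exceeding $C_0$;
\item $\Delta$ stays in this interval and its final value is positive;
\item $\Delta$ stays in this interval, its final value is $0$, and $F'\prec F$.
\end{itemize}
\end{defi}

\begin{lemma}\label{lem:beat}
A bounded expansion is canonical if and only if no expansion beats it.
\end{lemma}

\begin{proof}
Let $F$ be canonical. The first case is excluded by Proposition~\ref{prop:prefix}, the second by optimality, and the third because $F$ is the least optimal expansion.

Conversely, suppose that $F$ is not canonical, and let $F'$ be the canonical expansion of the same element. Proposition~\ref{prop:prefix}, with the roles interchanged, gives $\Delta\ge-C_0$ throughout. So either the first case occurs, or $\Delta$ stays in $[-C_0,C_0]$ and ends at $\|F\|-\|F'\|\ge0$. If this value is $0$, then $F$ is optimal and hence $F'\prec F$.
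\end{proof}

\begin{prop}\label{prop:regular}
The codes of the canonical expansions form a regular language.
\end{prop}

\begin{proof}
Regular languages are closed under Boolean operations, letter-to-letter projections, and adding or removing blanks at both ends. We may thus work with codes that are padded by at least $\rho$ blanks on either side.

We first check that the padded codes of bounded expansions form a regular language. Each mark must occur exactly once. The condition on the boundary at a vertex involves $2\rho+1$ consecutive letters. Connectivity fails if and only if the vertices can be given two colours such that every edge of the flow is monochromatic and some edge differs in colour from the vertex $1$. A nondeterministic automaton can guess such a colouring and verify it while remembering $2\rho+1$ levels.

Next, consider two padded codes of the same length, with their marks in the same places, read in parallel. Let $F,F'$ be the corresponding expansions, and set
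\[
\xi_h=\tau^{-h}\big(\val(F_{<h})-\val(F'_{<h})\big).
\]
Then $\xi_{h+1}=\tau^{-1}(\xi_h+e_h)$, where $e_h\in K$ depends only on the two letters on level $h$. By Lemma~\ref{lem:carry}, $F$ and $F'$ represent the same element if and only if this sequence, which starts at $0$, stays in a fixed finite set $X$ and ends at $0$. This can be tested with finitely many states. So can the three cases in the definition of beating, since $\Delta$ only has to be followed until it leaves $[-C_0,C_0]$.

The pairs in which $F'$ beats $F$ therefore form a regular language. Projecting to $F$ and removing the padding, we see that the codes of beaten expansions form a regular language. The claim now follows from Lemma~\ref{lem:beat}.
\end{proof}

\begin{theorem}\label{thm:rational}
The growth series of a digital group is a rational function for every finite generating set.
\end{theorem}

\begin{proof}
Take a deterministic automaton for the language of Proposition~\ref{prop:regular}, and delete all states that lie on no accepting path. Give weight $z^n$ to a transition whose letter records $n$ edges, and let $T(z)$ be the resulting transition matrix. Accepting paths correspond bijectively to group elements, and the path of $g$ has weight $z^{|g|}$.

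There are only finitely many elements of each length, so no cycle has weight $z^0$. Hence $T(0)$ is nilpotent, and
\[
\sum_{g\in G}z^{|g|}=\boldsymbol{u}^{\top}\big(I-T(z)\big)^{-1}\boldsymbol{v},
\]
where $\boldsymbol{u}$ and $\boldsymbol{v}$ are the indicator vectors of the initial state and the accepting states.
\end{proof}

\begin{cor}\label{cor:sol}
The fundamental group of a closed Sol $3$-manifold, and indeed every finitely generated group quasi-isometric to Sol, has rational growth with respect to every finite generating set. In particular, its exponential growth rate is always an algebraic number.
\end{cor}

\section{A transcendence theorem for conjugacy growth}\label{sec:conj}

In this section, we assume that $G=K\rtimes\langle t\rangle$ and that $K$ is infinite. The \emph{height} of $kt^m$ is $m$. It is invariant under conjugation, and $|m|\le\rho\,|kt^m|$. The conjugacy classes of height $m$ correspond to the $\tau$-orbits in
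\[
Q_m=K/(1-\tau^m)K.
\]
We deal with height $0$ by the method of the previous section, and with positive height by counting blocks.

\begin{prop}\label{prop:zero}
The conjugacy classes of height $0$ have a rational generating function.
\end{prop}

\begin{proof}
Call a connected flow with boundary $0$ and value $k$ a \emph{closed expansion} of $k$; the empty flow is allowed. The conjugates of $k$ are the elements $t^{-h}kt^h$, so the least weight of a closed expansion is $\ell(k)$. Closed expansions of this weight, which we again call optimal, are bounded by Lemma~\ref{lem:bounded}. Proposition~\ref{prop:prefix} holds for closed expansions with the same proof, except that Lemma~\ref{lem:repair} is applied with $u=v\in W_h$.

We encode closed expansions without marks, so that a code determines a flow up to translation. Beating is defined as before, between closed expansions of the same $k$. The proof of Proposition~\ref{prop:regular} shows that the codes of unbeaten bounded closed expansions form a regular language. In the test for connectivity, one now looks for two edges of different colours. There are finitely many codes of each weight, so this language has a rational generating function, as in Theorem~\ref{thm:rational}.

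Suppose that the $\tau$-orbit of $k$ is infinite. Up to translation, there are finitely many connected flows of weight $\ell(k)$, and at most one translate of each has value $k$. So $k$ has a least optimal closed expansion. By the proof of Lemma~\ref{lem:beat}, this is the only unbeaten one. Its translate plays the same role for $\tau k$. Thus every infinite orbit contributes exactly one code, of weight $\ell(k)$.

The elements with finite orbit form a finitely generated submodule of $K$. It is annihilated by $P$ and by some $x^p-1$, and it is finite because these two polynomials are coprime over $\mathbb{Q}$. An unbeaten expansion is optimal, so these elements contribute only finitely many codes. The two generating functions therefore differ by a polynomial.
\end{proof}

Let $B(n)$ be the number of blocks of length at most $n$. Approximate additivity forces purely exponential growth.

\begin{lemma}\label{lem:count}
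There is a constant $\lambda>1$ such that $B(n)\asymp\lambda^n$.
\end{lemma}

\begin{proof}
Given a block $g$ with $|g|\le n+n'$, choose a digit string for it and write $g=g_1g_2$, where $g_1$ is the longest prefix with $|g_1|\le n$. Either $g_2=1$ or $|g_1|\ge n-O(1)$. By Proposition~\ref{prop:additive}, $|g_2|\le n'+C$ for a fixed integer $C$. Thus
\[
B(n+n')\le B(n)B(n'+C),
\]
which means that $B(n+C)$ is submultiplicative. By Fekete's lemma, $\lambda=\lim B(n)^{1/n}$ exists and $B(n+C)\ge\lambda^n$.

For the upper bound, suppose that $g_1g_2=g_1'g_2'$ for four blocks with $|g_1|=|g_1'|$, where the height of $g_1$ is at most that of $g_1'$. Write $g_1'=g_3g_4$ with blocks $g_3,g_4$ such that $g_3$ has the same height as $g_1$. Lemma~\ref{lem:carry} shows that $g_1^{-1}g_3$ lies in a fixed finite set. Proposition~\ref{prop:additive} then gives
\[
|g_4|\le|g_1'|-|g_3|+C_1=O(1),
\]
so $|g_1^{-1}g_1'|=O(1)$. Consequently, if $A(n)$ is the number of blocks of length exactly $n$, then $A(n)B(n')\le C'B(n+n')$ for a constant $C'$. Iterating, we get $B(Nn)\ge(A(n)/C')^N$, and letting $N\to\infty$ yields $A(n)\le C'\lambda^n$.

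It remains to exclude $\lambda=1$, in which case $B(n)=O(n)$. The sets $K_m$ increase with $m$, and blocks of height $m$ have length $O(m)$. Hence
\[
m\,|K_m|\le\sum_{m\le i<2m}|K_i|=O(m),
\]
so $|K_m|$ is bounded. But every finite subset of $K$ is mapped into some $K_m$ by a power of $\tau$, by Lemma~\ref{lem:digits}. This contradicts the assumption that $K$ is infinite.
\end{proof}

\begin{lemma}\label{lem:cyclic}
Every block $g$ satisfies $|g|-C_1\le\ell(g)\le|g|$. Moreover, there is a constant $C_2$ such that, for all $m\ge1$, every element of $Q_m$ has at least one and at most $C_2$ representatives in $K_m$.
\end{lemma}

\begin{proof}
Proposition~\ref{prop:additive} gives $|g^N|\ge N(|g|-C_1)$. On the other hand, $|g^N|\le N\ell(g)+O_g(1)$. The first statement follows as $N\to\infty$.

Representatives exist by Lemma~\ref{lem:digits}. Suppose that $k,k'\in K_m$ and $k-k'=(1-\tau^m)y$. Then
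\[
-y+\sum_{i=0}^{2N-1}\tau^{im}(k-k')+\tau^{2Nm}y=0 .
\]
Expand $y$ with digits in $D$, and take $N$ so large that the digits of $y$ lie below position $Nm$ and those of $\tau^{2Nm}y$ above it. The displayed relation has digits in the fixed set $D+D-D-D$, and its part below position $Nm$ equals $-\tau^{Nm}y$. By Lemma~\ref{lem:carry}, $y$ lies in a fixed finite set.
\end{proof}

\begin{theorem}\label{thm:conj}
Let $G=K\rtimes\langle t\rangle$ be finitely generated, with $K$ infinite abelian and $P(\tau)=0$ for a polynomial $P\in\Z[x]$ without zeros of modulus $1$. For every finite generating set, the number $c_+(n)$ of conjugacy classes of positive height with $\ell\le n$ satisfies
\[
c_+(n)\asymp\frac{\lambda^n}{n}\qquad(n\to\infty)
\]
for some $\lambda>1$, and the conjugacy growth series of $G$ is transcendental.
\end{theorem}

\begin{proof}
A class of height $m\ge1$ corresponds to a $\tau$-orbit in $Q_m$, whose size $p$ divides $m$. By Lemma~\ref{lem:cyclic}, it contains between $p$ and $C_2p$ blocks. If the class has $\ell\le n$, then $m\le\rho n$, and all these blocks have length at most $n+C_1$. In particular,
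\[
c_+(n)\ge\frac{B(n)-1}{C_2\,\rho n}.
\]

For the upper bound, choose $\varepsilon>0$ with $|D|^\varepsilon<\lambda$. At most $B(n+C_1)/(\varepsilon n)$ of the classes have $p>\varepsilon n$. The group $Q_m$ is finite, so the kernel and the cokernel of $1-\tau^p$ on $Q_m$ have the same size. The cokernel is a quotient of $Q_p$, so $\tau^p$ has at most $|Q_p|\le|D|^p$ fixed points in $Q_m$. The classes with $p\le\varepsilon n$ therefore number
\[
O\big(n^2|D|^{\varepsilon n}\big)=o(\lambda^n/n).
\]
Together with Lemma~\ref{lem:count}, this proves the estimate for $c_+(n)$.

We finish with a standard criterion, see \cite{Flajolet,AC}. Inversion exchanges positive and negative heights. By Proposition~\ref{prop:zero}, the conjugacy growth series is thus the sum of a rational function and $2(1-z)\Phi(z)$, where $\Phi(z)=\sum_nc_+(n)z^n$. Our estimate shows that
\[
\Phi(z)\asymp\log\frac1{1-\lambda z}\qquad\text{as }z\uparrow1/\lambda .
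\]
An algebraic function would be asymptotic to a constant times a rational power of $1-\lambda z$, by Puiseux's theorem. Hence $\Phi$ is transcendental.
\end{proof}

To conclude, we go back to the groups of Section~\ref{sec:examples}.

\begin{example}[compare \cite{Brazil,CEG,CEH}]
For $|q|\ge2$ and every finite generating set, $BS(1,q)$ has a rational growth series and a transcendental conjugacy growth series. The second statement is the conjecture of Ciobanu, Evetts and Ho.
\end{example}

\begin{example}[compare \cite{Parry,Putman,CHP}]
Both statements hold for every hyperbolic torus bundle group $\Z^d\rtimes_A\Z$, with no restriction on the dimension, the trace or the generating set. Rationality of the growth series also holds for every group that contains one of these with finite index.
\end{example}

\begin{example}[compare \cite{Johnson,Mercier}]
Both statements hold for $L\wr\Z$, where $L$ is a nontrivial finite abelian group. They also hold for $\Z[1/6]\rtimes\Z$ with $t$ acting as multiplication by $3/2$.
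\end{example}

\begin{remark}
The absence of zeros of $P$ on the unit circle is used throughout Section~\ref{sec:elementary}. Our method says nothing about groups such as $\Z\wr\Z$, or about torus bundles whose monodromy has an eigenvalue of modulus $1$.
\end{remark}

\end{document}
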